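# The optimal arithmetic condition in the analytic KAM theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any number $d$ of degrees of freedom, we determine the frequency vectors for which the Lindstedt series of every analytic potential converges. They are also exactly the vectors for which invariant tori persist under real perturbations with arbitrarily small loss of analyticity. The condition is Bryuno's when $d=2$. When $d\ge3$ it is strictly weaker and depends on the directions of the near-resonances. We also show that Bryuno's condition is not necessary in Siegel's linearization theorem in $\mathbb C^n$, $n\ge2$.

## 1. Introduction

Throughout, $d\ge2$, $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, $|\cdot|$ is the Euclidean norm, and $\omega\in\mathbb R^d$ has rationally independent components. *Bryuno's condition* [Br] is
$$\sum_{n\ge0}2^{-n}\log\frac1{\Delta_n}<\infty,\qquad \Delta_n(\omega)=\min\{|\omega\cdot\nu|:\nu\in\mathbb Z^d,\ 0<|\nu|\le2^n\}.$$

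### Known results

Analytic invariant tori with Diophantine frequency persist [K], and their Lindstedt series converge [M]. Bryuno's condition suffices in place of the Diophantine one; see Rüssmann [R] and Gentile [G].

With two frequencies, Bryuno's condition is optimal. This is due to Yoccoz [Y] for germs of $\mathbb C$, to Davie [D] for the series of the semistandard and standard maps, and to Bounemoura [Bo] for twist maps and Tonelli Hamiltonians.

For $d\ge3$ the known necessary condition is much weaker, namely $\log(1/\Delta_n)=o(2^n)$ (Bessi [Be], Bounemoura [Bo]). Results beyond Bryuno's condition exist for skew products [KWYZ]. Argentieri and Corsi [AC] linearized torus diffeomorphisms under a direction-dependent sufficient condition that is strictly weaker than Bryuno's. They prove no converse, and they list holomorphic germs as an expected extension. The recent paper [CL] describes the problem of the optimal condition for $d\ge3$ as largely open.

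### The condition

For $k\ge0$ let
$$R_k=\{\nu\in\mathbb Z^d\setminus\{0\}:\ |\omega\cdot\nu|\le\exp(-2^k)\}.$$

**Definition.** Let $m\le n\le\infty$. A *chain on $[m,n)$* is a sequence of seminorms $p_m\ge p_{m+1}\ge\cdots$ on $\mathbb R^d$ such that
$$p_k(\nu)-p_{k+1}(\nu)\ge2^k\qquad\text{for all }\nu\in R_k,\ m\le k<n.\tag{1}$$
Its *size* is $\max_{|x|=1}p_m(x)$. Let $B_{m,n}(\omega)\in[0,\infty]$ be the infimum of the sizes of such chains, and put
$$\beta(\omega)=\lim_{m\to\infty}B_{m,\infty}(\omega).$$

Geometrically, the $p_k$ are support functions of nested convex bodies. At stage $k$, each supporting hyperplane with normal $\nu\in R_k$ moves inward by at least $2^k/|\nu|$. Bryuno's condition corresponds to requiring that all the bodies be balls.

### New results

For a seminorm $p$ and $g=\sum g_\nu e^{i\nu\cdot\theta}$, put $\|g\|_p=\sum|g_\nu|e^{p(\nu)}$. This is a Banach algebra norm. For a number $s\ge0$, $\|g\|_s$ means the case $p=s|\cdot|$. Write $\langle g\rangle=g_0$ and $D=\omega\cdot\partial_\theta$.

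An invariant torus $x=\theta+u(\theta)$ of $\frac12|I|^2+f(x)$ with frequency $\omega$ is given by a solution of
$$D^2u=-\nabla f(\theta+u),\qquad\langle u\rangle=0.\tag{2}$$
The *Lindstedt series* $\sum_{j\ge1}\varepsilon^ju^{(j)}(f)$ is the formal solution for the potential $\varepsilon f$. Its coefficients are determined recursively. We say that it *converges* if they are continuous functions with $\sup|u^{(j)}|\le M^j$ for some $M$.

**Theorem 1.** *The following are equivalent.*

**(i)** *$\beta(\omega)=0$.*

**(ii)** *Let $h(I)+\varepsilon f(x,I)$ be any real-analytic Hamiltonian near $\mathbb T^d\times\{I_0\}$ with $\nabla h(I_0)=\omega$ and $\det h''(I_0)\ne0$. Then the embedding $\theta\mapsto(\theta,I_0)$ continues, for small $\varepsilon$, to an invariant torus with flow $\dot\theta=\omega$, jointly analytic in $(\theta,\varepsilon)$.*

**(iii)** *The Lindstedt series converges for every real-analytic $f:\mathbb T^d\to\mathbb R$.*

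**(iv)** *For every norm $p$, every $\lambda\in(0,1)$ and every $\eta>0$, there is $\varepsilon>0$ such that, for all real $f$ with $\|f\|_p\le\varepsilon$, equation (2) has a real solution with $\|u\|_{\lambda p}\le\eta$.*

Statement (iv) assumes no regularity of $u$ with respect to $f$.

**Theorem 2.** *Bryuno's condition implies $\beta=0$, and is equivalent to it for $d=2$. For each $d\ge3$ there are non-Bryuno vectors $\omega,\tilde\omega$ with*
$$\beta(\omega)=0,\qquad\beta(\tilde\omega)=\infty,\qquad|\log\Delta_n(\omega)-\log\Delta_n(\tilde\omega)|=O(2^{n/3}).$$

So two vectors whose Bryuno series differ by an absolutely convergent series can behave in opposite ways.

**Theorem 3.** *Let $\omega=(\alpha,-1)\in\mathbb R^{n+1}$ satisfy $\beta(\omega)<\infty$, and let $\Lambda=\operatorname{diag}(e^{2\pi i\alpha_j})$. Then every holomorphic germ $\Lambda z+O(|z|^2)$ of $\mathbb C^n$ is holomorphically linearizable. For every $n\ge2$, this applies to some $\Lambda$ that violates Bryuno's condition for germs.*

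We do not claim a converse to Theorem 3. When $\beta>0$ we prove that (ii)–(iv) all fail, but we do not construct a single real Hamiltonian with no analytic torus of frequency $\omega$.

### Origin of the ideas

The starting point is Gentile's multiscale analysis [G]. There the small divisors are sorted into scales adapted to $\omega$, and each scale is paid for with a share of the Fourier decay, through a Siegel–Bryuno counting lemma. We make that share a difference of seminorms (Section 3).

Direction-dependent loss of analyticity, and examples with rotating resonances, appear in [AC]. Our Newton step is the Lagrangian one of Moser and Salamon–Zehnder [SZ]. Lower bounds from one-sided potentials with positive coefficients go back to Davie [D]. The main new step is Proposition 7, which recovers a chain from the Lindstedt coefficients.

## 2. Elementary properties of chains

Put $r_k=\min_{\nu\in R_k}|\nu|$ and $a_k=2^k/r_k$. Clearly $B_{m,n}$ increases with the interval $[m,n)$.

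**Lemma 4.**

(a) *$B_{l,n}\le B_{l,m}+B_{m,n}$ and $B_{k,k+1}\le a_k$.*

(b) *$B_{m,\infty}=\sup_{n<\infty}B_{m,n}$.*

(c) *Requiring (1) only for $|\nu|<4^k$ changes $B_{m,n}$ by at most $2^{1-m}$.*

(d) *If $3\le m<n$ and $|\omega-\omega'|\le\exp(-2^n)$, then $B_{m+1,n+1}(\omega')\le2B_{m,n}(\omega)+2^{-m}$.*

*Proof.* (a) Extend two chains constantly outside their intervals and add them. For a single step take $p_k=a_k|\cdot|$ and $p_{k+1}=0$.

(b) Seminorms of bounded size are equi-Lipschitz, so we can take a diagonal limit.

(c) Add $2^{1-k}|\cdot|$ to $p_k$.

(d) Let $m<k\le n$, $\nu\in R_k(\omega')$ and $|\nu|<4^k$. Then $|\omega\cdot\nu|\le(1+4^k)e^{-2^k}\le e^{-2^{k-1}}$, so $\nu\in R_{k-1}(\omega)$. Take $p'_k=2p_{k-1}$ and use (c). ∎

## 3. A counting lemma and Siegel's problem

Consider a finite rooted tree whose vertices carry vectors $\mu_v\in\mathbb Z^d$. Let $\nu_v$ be the sum of $\mu_w$ over $v$ and its descendants, and let $N_k=\#\{v:\nu_v\in R_k\}$. The next lemma is a directional version of [G, Lemma 3].

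**Lemma 5.** *Suppose $\nu_v\ne\nu_w$ whenever $w$ is a proper descendant of $v$. Then for every chain on $[m,\infty)$,*
$$\sum_{k>m}2^kN_k\le4\sum_vp_m(\mu_v).$$

*Proof.* For $k>m$, detach from its parent every $v$ with $\nu_v\in R_k$, and call the resulting components *$k$-clusters*. Let the $m$-clusters be the single vertices. Put $\mu(T)=\sum_{v\in T}\mu_v$, and let $\Sigma_k=\sum_Tp_k(\mu(T))$, summed over the $k$-clusters.

Each $k$-cluster is a union of $(k-1)$-clusters. Hence $\sum_Tp_{k-1}(\mu(T))\le\Sigma_{k-1}$, where the sum is again over $k$-clusters.

The $N_k$ clusters whose top vertex $v$ has $\nu_v\in R_k$ form a forest, so at least half of them have at most one child cluster. For these, $\mu(T)$ equals $\nu_v$, or $\nu_v-\nu_w$ with $\nu_w\in R_k$. Thus $\mu(T)\neq0$ and $|\omega\cdot\mu(T)|\le2e^{-2^k}$, so $\mu(T)\in R_{k-1}$. By (1), $\Sigma_{k-1}-\Sigma_k\ge2^{k-2}N_k$. Now sum over $k$. ∎

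*Proof of the first part of Theorem 3.* Write the germ as $\Lambda z+g(z)$, with eigenvalues $\lambda_i$. Its formal linearization $h=z+\cdots$ satisfies
$$h_{Q,i}=(\lambda^Q-\lambda_i)^{-1}[g_i\circ h]_Q,\qquad|Q|_1\ge2.$$
Iterating expresses $h_{Q,i}$ as a sum over trees. A vertex $v$ carries a monomial $z^{Q_v}\mathbf e_{i_v}$ of $g$ and has at most $|Q_v|_1$ children. Moreover $\sum_v(|Q_v|_1-1)=|Q|_1-1$.

Let $\nu'_v$ be the sum of $Q_w-\mathbf e_{i_w}$ over $v$ and its descendants. Put $\nu_v=(\nu'_v,l_v)$, where $l_v$ is an integer nearest to $\alpha\cdot\nu'_v$. The divisor at $v$ has modulus $|e^{2\pi i\alpha\cdot\nu'_v}-1|\ge|\omega\cdot\nu_v|$.

The coordinate sum of $\nu'_v$ is positive and increases strictly toward the root. So Lemma 5 applies with $\mu_v=\nu_v-\sum_{w\text{ child of }v}\nu_w$, and $|\mu_v|\le C|Q_v|_1$. Choosing $m$ with $B_{m,\infty}<\infty$, we get
$$\sum_v\log\frac1{|\omega\cdot\nu_v|}\le2^{m+1}|Q|_1+2\sum_{k>m}2^kN_k\le C'|Q|_1.$$
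Hence $|h_{Q,i}|\le e^{C'|Q|_1}H_{Q,i}$, where $H=z+\hat g(H)$ and $\hat g$ is $g$ with its coefficients replaced by their moduli. The series $H$ converges by the implicit function theorem, so $h$ converges. ∎

The non-Bryuno examples are constructed in Section 7.

## 4. Sufficiency

Let $\ell$ be bounded and holomorphic on the complex ball $\mathcal V=\{|v-\omega|<\tau\}$, with $\ell''(\omega)$ invertible. Fix a seminorm $q$ and $s>0$. For $g(x,v)=\sum g_\nu(v)e^{i\nu\cdot x}$ with $g_\nu$ holomorphic on $\mathcal V$, put
$$\|g\|_*=\sum_\nu\sup_{\mathcal V}|g_\nu|\,e^{q(\nu)+20s|\nu|}.$$
For the Lagrangian $L=\ell+g$ and $\varphi=\theta+u$, define
$$E(u)=D[L_v(\varphi,D\varphi)]-L_x(\varphi,D\varphi).$$

**Proposition 6.** *There is $m_0$, depending only on $d,s,\tau$ and upper bounds for $|\omega|$, $\sup|\ell|$ and $|\ell''(\omega)^{-1}|$, with the following property. If $m\ge m_0$ and $B_{m,\infty}(\omega)<s$, then there is a holomorphic map $g\mapsto u$ on the ball $\|g\|_*<\exp(-9\cdot2^m)$ such that*
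$$E(u)=0,\qquad\langle u\rangle=0,\qquad\|u\|_{q+s|\cdot|}\le\exp(-2^m).$$
*It sends $0$ to $0$, and $u$ is real when $L$ is real.*

*Proof.* **Identities.** Evaluate $L$ and its derivatives at $(\varphi,D\varphi)$, and put
$$U=\partial\varphi,\quad V=\partial[L_v],\quad A=U^TL_{vv}U,\quad\Omega=U^TV-V^TU,\quad\tilde E=U^TE.$$
With $\psi=U^TL_v$, the chain rule gives $\tilde E=D\psi-\nabla_\theta[L]$ and $\Omega=\partial\psi-(\partial\psi)^T$. Therefore
$$\langle\tilde E\rangle=0,\qquad\langle\Omega\rangle=0,\qquad D\Omega=\partial\tilde E-(\partial\tilde E)^T.\tag{3}$$
Differentiating $E$ in the direction $Uw$ gives
$$E'(u)[Uw]=(\partial E)w+VDw+D(L_{vv}UDw)-L_{xv}UDw.$$
Since $V^T=U^TL_{xv}+(DU)^TL_{vv}$, it follows that
$$U^TE'(u)[Uw]=D(A\,Dw)+\Omega\,Dw+U^T(\partial E)w.\tag{4}$$

**Norms.** Take a chain on $[m,\infty)$ of size less than $s$. We make two Newton steps for each $k$. For $j\ge2m$ put
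$$k=\lfloor j/2\rfloor,\qquad X_j=\exp(2^{j/2}),\qquad P_j=q+(s+2^{-j})|\cdot|+\tfrac{15}2\big(p_{\lfloor j/2\rfloor}+p_{\lceil j/2\rceil}\big).$$
For large $m$ we have $P_j\le q+17s|\cdot|$. Also
$$P_j-P_{j+1}=2^{-j-1}|\cdot|+\tfrac{15}2(p_k-p_{k+1}).\tag{5}$$

Let $\Pi$ be the projection onto the Fourier modes in $R_k$. Let $G$ equal $D^{-1}$ on the modes outside $R_k\cup\{0\}$, and $0$ on the others. Write $X=X_j$, and write $\lesssim$ for an inequality up to a factor $C2^{Cj}$. Then:

- $G$ has norm at most $X$ for every weight.
- A bounded number of derivatives costs a factor $\lesssim1$, if we give up the first term of (5).
- $\Pi$ gains a factor $X^{-5}$, if we give up the second term of (5). This follows from (1) and $\frac{15}2\ge5\sqrt2$.

The two terms may be given up in either order, and all intermediate weights are norms.

For any seminorm $P\le q+17s|\cdot|$ we have $\|e^{i\nu\cdot(\theta+u)}\|_P\le e^{P(\nu)+|\nu|\|u\|_P}$. Expand $L$ in Fourier series in $x$ and Taylor series in $v$. This shows that the first and second derivatives of $L$, evaluated at $(\theta+u,\omega+u')$, are bounded holomorphic functions of $(u,u')$ on a fixed ball of the $P$-algebra. The bounds are uniform in $P$.

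**Iteration.** We construct $u_j$ of mean zero with
$$\|u_j\|_{P_j}+\|\partial u_j\|_{P_j}\le\sum_{2m\le i<j}X_i^{-5},\qquad\|E(u_j)\|_{P_j}\le X_j^{-8}.\tag{6}$$
For large $m$, $u_{2m}=0$ satisfies (6).

Suppose $u=u_j$ satisfies (6). In the $P_j$-algebra, $U$ is close to the identity and $A$ is close to $\ell''(\omega)$. So $U$, $A$ and $\langle A^{-1}\rangle$ have bounded inverses. Define
$$z=A^{-1}(c-G\tilde E),\qquad w=Gz-\langle U\,Gz\rangle,\qquad u_{j+1}=u+Uw,$$
where the constant vector $c$ is chosen so that $\langle z\rangle=0$. Since $\langle U\rangle$ is the identity, $\langle Uw\rangle=0$. Moreover $\|z\|_{P_j}\lesssim X^{-7}$ and $\|w\|_{P_j}\lesssim X^{-6}$. This gives the first half of (6) for $j+1$.

We have $Dw=z-\Pi z$. By (3), $D(A\,Dw)=-\tilde E+\Pi\tilde E-D(A\,\Pi z)$. So (4) yields
$$U^TE(u_{j+1})=\Pi\tilde E-D(A\,\Pi z)+\Omega(z-\Pi z)+U^T(\partial E)w+U^T\mathcal N,$$
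where $\mathcal N=E(u+Uw)-E(u)-E'(u)[Uw]$.

We estimate each term in the norm $P_{j+1}$.

- The first two terms are $\lesssim X^{-13}$ and $\lesssim X^{-12}$.
- By (3), $\Omega=\Pi\Omega+G(\partial\tilde E-(\partial\tilde E)^T)$, which is $\lesssim X^{-5}$. So the third term is $\lesssim X^{-12}$.
- The fourth term is $\lesssim X^{-14}$.
- The last term is $\lesssim\|w\|_{P_j}^2\lesssim X^{-12}$, by Cauchy's estimate.

Since $12>8\sqrt2$ and $X_{j+1}=X^{\sqrt2}$, the second half of (6) follows when $m$ is large.

The $u_j$ converge in $\|\cdot\|_{q+s|\cdot|}$, uniformly in $g$. Each step is holomorphic in $g$ and preserves reality, so the limit has the stated properties. ∎

**(i)⇒(ii).** The Legendre transform of $h+\varepsilon f$ near $I_0$ has the form $\ell(v)+g_\varepsilon(x,v)$. Here $\ell''(\omega)=h''(I_0)^{-1}$, and $g_\varepsilon=O(\varepsilon)$ is holomorphic in all variables on a fixed complex neighbourhood. Apply Proposition 6 with $q=0$, $s$ small and $m$ large. The torus is $(\varphi,L_v(\varphi,D\varphi))$.

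**(i)⇒(iv).** Take $L=\frac12v\cdot v-f(x)$ and $q=\lambda p$. Choose $s$ with $20s|\cdot|\le(1-\lambda)p$, and then $m$ large.

**(ii)⇒(iii).** Write the torus as $x=\theta+u_\varepsilon(\theta)$. Then $u_\varepsilon(\theta-\langle u_\varepsilon\rangle)-\langle u_\varepsilon\rangle$ solves (2) for $\varepsilon f$ and is analytic in $\varepsilon$. Its Taylor series is the Lindstedt series.

## 5. Recovering a chain from the Lindstedt series

Given an orthonormal basis of $\mathbb R^d$ with coordinates $x^1,\dots,x^d$, put
$$\Gamma=\{x:x^i\ge0\ \ \forall i\},\qquad\Gamma'=\Big\{x:x^i\ge\frac{|x|}{2\sqrt d}\ \ \forall i\Big\},\qquad|x|_\Gamma=\sum_i|x^i|.$$
The norm $|\cdot|_\Gamma$ is additive on $\Gamma$, and $x\cdot y\ge0$ for $x,y\in\Gamma$. Fix finitely many bases whose cones $\Gamma'$ cover $\mathbb R^d$. For each of them fix $\zeta=\zeta_\Gamma\in\mathbb Z^d$ with all $\zeta^i\ge1$, and let $S=(\Gamma\cap\mathbb Z^d)\setminus\{0\}$.

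For $\rho,\delta>0$ consider the complex potential
$$F(x)=-\delta\sum_{\mu\in S}e^{-\rho|\mu|_\Gamma}e^{i\mu\cdot x}.\tag{7}$$
With $v=iu=\sum_{\nu\in S}v_\nu e^{i\nu\cdot\theta}$, equation (2) becomes
$$(\omega\cdot\nu)^2v_\nu=\delta\sum_{\mu\in S}\mu\,e^{-\rho|\mu|_\Gamma}\,[e^{\mu\cdot v}]_{\nu-\mu},\tag{8}$$
where $[\cdot]_\kappa$ denotes a Fourier coefficient. This is a recursion in $|\nu|_\Gamma$ involving only finite sums. Its formal solution is $i$ times the Lindstedt series of $F$ at $\varepsilon=1$, in which each mode receives finitely many contributions.

By induction, $v_\nu\in\Gamma$. Hence all coefficients of $e^{\mu\cdot v}$ are nonnegative for $\mu\in S$. Define $W(0)=0$ and, for $\nu\in S$,
$$W(\nu)=W_\Gamma(\nu)=\log\max\big\{e^{\rho|\kappa|_\Gamma}[e^{\mu\cdot v}]_\kappa:\ \mu\in S,\ \kappa\in S\cup\{0\},\ \mu+\kappa=\nu\big\}.$$

**Proposition 7.** *There are $C_0$ and $m_1$, depending only on $d$, with the following property. Let $m_1\le m<n<\infty$, $\rho>0$, $\delta=\exp(-2^m)$, and let $N\ge1$ be an integer. If*
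$$M:=\max_\Gamma\frac{W_\Gamma(N\zeta_\Gamma)+2^n}{N}\le1,$$
*then $B_{m,n}(\omega)\le C_0M$.*

*Proof.* Fix $\Gamma$.

**Step 1: properties of $W$.** Taking $\kappa=0$ shows that $W\ge0$. Positivity and $e^{(\mu+\mu')\cdot v}=e^{\mu\cdot v}e^{\mu'\cdot v}$ give
$$W(\nu+\nu')\ge W(\nu)+W(\nu').\tag{9}$$
Since $\zeta\cdot\mu\ge1$ for $\mu\in S$, equation (8) gives, for $\nu\in S$,
$$e^{W(\nu+\zeta)}\ge e^{\rho|\nu|_\Gamma}\,\zeta\cdot v_\nu\ge\delta\,(\omega\cdot\nu)^{-2}e^{W(\nu)}.$$
Therefore
$$W(\nu+\zeta)\ge W(\nu)+2^k\qquad(\nu\in R_k\cap S,\ k\ge m).\tag{10}$$

**Step 2: a concave model.** Let $\gamma=1/(d+1)$. Define functions on $\Gamma$ by $\Phi_m=0$ and
$$\Phi_{k+1}(x)=\sup\Big\{\Phi_k(y)+\sum_it_i\big(\Phi_k(\mu_i)+\gamma2^k\big)\Big\}.$$
The supremum is over all finite decompositions $x=y+\sum_it_i(\mu_i+\zeta)$ with $y\in\Gamma$, $t_i\ge0$ and $\mu_i\in R_k\cap S$.

By induction, each $\Phi_k$ is nonnegative, bounded by a multiple of $|\cdot|_\Gamma$, positively homogeneous and superadditive. In particular it is concave. Also $\Phi_{k+1}\ge\Phi_k$.

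It is enough to use decompositions with at most $d$ nonzero $t_i$. Indeed, for fixed $y$ and $\mu_i$ we are maximizing an affine function of $(t_i)$ on a compact polytope, and its vertices have at most $d$ nonzero coordinates.

**Step 3: rounding.** We claim that
$$W(\nu)\ge\Phi_k(\nu)-d\gamma2^k\qquad(\nu\in S\cup\{0\},\ k\ge m).\tag{11}$$
This is clear for $k=m$. Assume it for $k$, and take a decomposition $\nu=y+\sum_{i=1}^dt_i(\mu_i+\zeta)$. By (10) and (11),
$$W(\mu_i+\zeta)\ge\Phi_k(\mu_i)+\gamma2^k.$$
Write $\{t\}=t-\lfloor t\rfloor$. The vector
$$\nu'=\nu-\sum_i\lfloor t_i\rfloor(\mu_i+\zeta)=y+\sum_i\{t_i\}(\mu_i+\zeta)$$
lies in $S\cup\{0\}$, and $\Phi_k(\nu')\ge\Phi_k(y)+\sum_i\{t_i\}\Phi_k(\mu_i)$. By (9) and (11),
$$\begin{aligned}W(\nu)&\ge\sum_i\lfloor t_i\rfloor\big(\Phi_k(\mu_i)+\gamma2^k\big)+\Phi_k(\nu')-d\gamma2^k\\&\ge\Phi_k(y)+\sum_it_i\big(\Phi_k(\mu_i)+\gamma2^k\big)-2d\gamma2^k.\end{aligned}$$
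Taking the supremum proves (11) for $k+1$.

**Step 4: the seminorms.** Applying (11) at $N\zeta$ gives $\Phi_n(\zeta)\le M$. For $x\in\Gamma$ we have $|x|\zeta-x\in\Gamma$. Hence $\Phi_k(x)\le M|x|$ for $k\le n$.

At a point $x\in\Gamma'\setminus\{0\}$, the concave homogeneous function $\Phi_k$ has a supergradient $l$. It satisfies $l\cdot x=\Phi_k(x)$, and $l\cdot y\ge\Phi_k(y)\ge0$ for all $y\in\Gamma$. So all $l^i\ge0$, and $l\cdot x\ge|l||x|/(2\sqrt d)$. It follows that $|l|\le2\sqrt d\,M$.

Consequently the compact sets
$$K_k=\{l:\ |l|\le2\sqrt d\,M,\ \ l\cdot y\ge\Phi_k(y)\text{ for all }y\in\Gamma\},\qquad m\le k\le n,$$
are nonempty and decreasing, and $\min_{l\in K_k}l\cdot x=\Phi_k(x)$ for $x\in\Gamma'$. Their widths
$$p_k^\Gamma(x)=\max_{l\in K_k}l\cdot x-\min_{l\in K_k}l\cdot x$$
are decreasing seminorms, bounded by $4\sqrt d\,M|x|$.

Let $\mu\in R_k\cap\Gamma'$ with $m\le k<n$. Every $l\in K_{k+1}$ satisfies
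$$l\cdot\mu\ge\Phi_{k+1}(\mu+\zeta)-l\cdot\zeta\ge\Phi_k(\mu)+\gamma2^k-2\sqrt d\,|\zeta|.$$
If $m_1$ is large, this gives $p_k^\Gamma(\mu)-p_{k+1}^\Gamma(\mu)\ge\gamma2^{k-1}$. Since the cones $\Gamma'$ cover $\mathbb R^d$, the seminorms $p_k=(2/\gamma)\sum_\Gamma p_k^\Gamma$ form the required chain. ∎

**(iii)⇒(i).** Take $f_\nu=e^{-s|\nu|}$. The coefficients $u^{(1)}_\nu=i\nu f_\nu/(\omega\cdot\nu)^2$ must be bounded, for every $s>0$. Hence
$$\log^+(1/|\omega\cdot\nu|)=o(|\nu|).\tag{12}$$
So $D^{-1}$, acting on functions of mean zero, is bounded from $\|\cdot\|_s$ to $\|\cdot\|_{s'}$ whenever $s'<s$.

Fix a small $\eta>0$. By the recursion that defines it, $u^{(j)}$ is a continuous homogeneous polynomial of degree $j$ on the complex Banach space $\{\|f\|_{\eta/2}<\infty\}$, with values in $C(\mathbb T^d)$. By (iii) and Baire's theorem, there is a ball of real potentials, with centre $f_0$ and radius $r$, on which $\sup|u^{(j)}|\le H^j$ for a single $H$ and all $j$.

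The symmetric multilinear form of $u^{(j)}$ is
$$T_j(g_1,\dots,g_j)=\frac1{2^jj!}\sum_{\sigma\in\{\pm1\}^j}\sigma_1\cdots\sigma_j\;u^{(j)}\Big(f_0+\sum_i\sigma_ig_i\Big).$$
Taking real $g_i$ of norm at most $r/j$ shows that $T_j$ has norm at most $(eH/r)^j$ on real arguments. Splitting into real and imaginary parts, we get
$$\sup|u^{(j)}(f)|\le\big(2eH\|f\|_{\eta/2}/r\big)^j\qquad\text{for all complex }f.$$

Apply this to (7) with $\rho=\eta$ and $\delta=\exp(-2^m)$. For large $m$, the series for $v$ converges uniformly and $\sup|v|\le\eta$. Then $[e^{\mu\cdot v}]_\kappa\le e^{\eta|\mu|}$, so $W(\nu)\le\eta|\nu|_\Gamma$.

Let $N\to\infty$ in Proposition 7. This gives $B_{m,n}\le C\eta$ for all $n$, with $C$ depending only on $d$. By Lemma 4(b), $\beta(\omega)\le C\eta$. Since $\eta$ is arbitrary, $\beta(\omega)=0$. ∎

## 6. Necessity for real persistence

We prove (iv)⇒(i), which completes Theorem 1. Assume (iv).

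**Step 1: (12) holds.** Fix $s>0$. By (iv) there is $\varepsilon>0$ such that, for every $\nu\ne0$, the potential $\varepsilon e^{-s|\nu|}\cos(\nu\cdot x)$ has a real solution $u$ with $\sup|\partial u|\le1$.

Put $\sigma=\omega\cdot\nu$ and $c=\varepsilon|\nu|^2e^{-s|\nu|}$. The function $y(t)=\sigma t+\nu\cdot u(\omega t)$ solves $\ddot y=c\sin y$ and has mean speed $\sigma\ne0$. It is therefore a rotating pendulum orbit, and $y(t)-\sigma t$ has period $2\pi/|\sigma|$.

By rational independence, $\nu\cdot u$ then has Fourier modes only in $\mathbb Z\nu$. Thus $\nu\cdot u=\chi(\nu\cdot\theta)$ with $|\chi'|\le1$, and so $|\dot y|\le2|\sigma|$. Conservation of $\frac12\dot y^2+c\cos y$ gives $\max\dot y^2\ge4c$. Hence $\sigma^2\ge c$. As $s$ is arbitrary, (12) follows. In particular $a_k\to0$.

**Step 2: stability in the frequency.** *There are $C,\eta_0>0$ such that the following holds. Let $\|f\|_3\le1$ and $|\omega'-\omega|\le1$. If $u,u'$ solve (2) with frequencies $\omega,\omega'$ respectively, and $\|u\|_2,\|u'\|_2\le\eta_0$, then*
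$$\|u-u'\|_0\le C|\omega-\omega'|.\tag{13}$$

To prove this, use the notation of Section 4 for the frequency $\omega$, and write $\xi=u'-u=Uw$. Since $E(u)=0$, (3) gives $\Omega=0$. Then (4) gives
$$D(A\,Dw)=U^T(E(u')-\mathcal N),\qquad\|E(u')\|_1\le C|\omega-\omega'|,\qquad\|\mathcal N\|_1\le C\|\xi\|_1^2.$$
Invert $D$ twice, using (12). The constants of integration are fixed by $\langle Dw\rangle=0$ and $\langle Uw\rangle=0$. We obtain
$$\|\xi\|_0\le C\big(|\omega-\omega'|+\|\xi\|_1^2\big).$$
By Cauchy–Schwarz, $\|\xi\|_1^2\le\|\xi\|_0\|\xi\|_2\le2\eta_0\|\xi\|_0$. For small $\eta_0$ this proves (13).

**Step 3: a bootstrap.** *There is $C_1=C_1(d)$ such that, for each small $\eta>0$, all sufficiently large $m$ and all finite $n>m$,*
$$B_{m,n}(\omega)\le1\quad\Longrightarrow\quad B_{m,n}(\omega)\le C_1\eta.\tag{14}$$

This suffices. Indeed $B_{m,n+1}\le B_{m,n}+a_n$ and $a_n\to0$, so induction on $n$ gives $B_{m,n}\le C_1\eta$ for all $n$. Hence $\beta(\omega)\le C_1\eta$ for every small $\eta$.

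We now prove (14). Every requirement below that $m$ be large is independent of $n$. We may assume $a_m+\dots+a_{m+5}\le\eta$, and hence $n>m+5$.

*A nearby Diophantine frequency.* Let $J\ge1$ be an integer to be fixed below, independently of $m$ and $n$. Put $n'=n+J$ and $\delta'=\exp(-2^{n'})$. For large $m$ we have $B_{m,n'}(\omega)\le2$.

The slab $\{\omega':|\omega'\cdot\nu|<c\delta'|\nu|^{-d}\}$ occupies a fraction $O(c|\nu|^{-d-1})$ of the ball $|\omega'-\omega|\le\delta'$. So for a small $c=c(d)$, some $\omega'$ in this ball avoids all these slabs.

If $k>n'$ and $\nu\in R_k(\omega')$, then $|\nu|^d\ge c\exp(2^{k-1})$, so $|\nu|\ge4^k$ for large $m$. Lemma 4(a), (c), (d) now give $B_{m+1,\infty}(\omega')<5$.

*Two families of tori.* Take $F$ as in (7), with $\rho=101$ and $\delta=\exp(-2^{m+5})$. For complex $t$ with $|t|\le1/\eta$ put $f_t=\operatorname{Re}F+t\operatorname{Im}F$, so that $f_i=F$. We have $\|f_t\|_{(\rho-\eta)|\cdot|_\Gamma}\le C_\eta\delta$.

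Apply Proposition 6 to $\omega'$, with $\ell=\frac12v\cdot v$, $q=0$, $s=5$ and starting index $m+1$. For large $m$ it gives solutions $u'_t$, holomorphic in $t$, with $\|u'_t\|_5\le\min(\eta,\eta_0)$. The same solution map is holomorphic along $\varepsilon F$, $|\varepsilon|<2$. So $u'_i$ is the sum of the Lindstedt series of $F$, and $iu'_i$ solves (8) for $\omega'$.

For real $t$ and large $m$, (iv) gives real solutions $u_t$ for $\omega$ with
$$\|u_t\|_{(\rho-2\eta)|\cdot|_\Gamma}\le\min(\eta,\eta_0).$$
By (13), $\|u_t-u'_t\|_0\le C\delta'$.

*From real $t$ to $t=i$.* Let $N=\lceil2^n/\eta\rceil$, and write $N\zeta=\mu+\kappa$ with $\mu\in S$ and $\kappa\in S\cup\{0\}$. The holomorphic function
$$\phi(t)=e^{-\eta|\mu|}\,[e^{i\mu\cdot u'_t}]_\kappa$$
satisfies $|\phi|\le1$ for $|t|\le1/\eta$. For real $t$, comparison with $u_t$ gives
$$|\phi(t)|\le e^{-(\rho-2\eta)|\kappa|_\Gamma}+C|\mu|\delta'\le2e^{-(\rho-2\eta)|\kappa|_\Gamma}.$$
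The last inequality holds once $J$ is large in terms of $\eta$ and $\omega$, because $|N\zeta|_\Gamma\le C2^n/\eta$. This fixes $J$.

In the upper half-disc of radius $1/\eta$, the arc has harmonic measure $\frac4\pi\arctan\eta\le2\eta$ at the point $i$. The two-constants theorem gives
$$|\phi(i)|\le2\exp\big(-(1-2\eta)(\rho-2\eta)|\kappa|_\Gamma\big).$$
Hence the function $W$ associated with $\omega'$ satisfies $W(N\zeta)\le\log2+204\,\eta N|\zeta|_\Gamma$, for each $\Gamma$.

Proposition 7 yields $B_{m+5,n}(\omega')\le C_2\eta$ with $C_2=C_2(d)$. By Lemma 4(d), $B_{m+6,n+1}(\omega)\le2C_2\eta+2^{-m}$. Adding $a_m+\dots+a_{m+5}$ proves (14). ∎

## 7. Comparison with Bryuno's condition

We have $r_k\le2^n$ exactly when $2^k\le\log(1/\Delta_n)$. So, with $s_n=\sum_{k:\,r_k\le2^n}2^k$,
$$s_n/2\le\log^+(1/\Delta_n)\le s_n+1.$$
Summing against $2^{-n}$ shows that Bryuno's condition is equivalent to $\sum a_k<\infty$. By Lemma 4(a), (b), it implies $\beta=0$.

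**Lemma 8.** *Let $\nu_j\in R_{k_j}$, with the $k_j$ distinct. Suppose that $\sum_j\big|\nu_j/|\nu_j|-\mathbf e\big|<\infty$ for a unit vector $\mathbf e$, and that $\sum_j2^{k_j}/|\nu_j|=\infty$. Then $\beta=\infty$.*

*Proof.* A chain on $[m,\infty)$ of size $r$ would satisfy, whenever $k_j\ge m$,
$$(p_{k_j}-p_{k_j+1})(\mathbf e)\ge2^{k_j}/|\nu_j|-2r\big|\nu_j/|\nu_j|-\mathbf e\big|.$$
The left sides sum to at most $r$, while the right sides sum to $\infty$. ∎

For $d=2$, take a shortest vector of each $R_k$. Up to sign, its direction is within $O(e^{-2^k})$ of a fixed unit vector orthogonal to $\omega$. By Lemma 8, $\sum a_k=\infty$ implies $\beta=\infty$. This proves the first sentence of Theorem 2.

**Lemma 9.** *Let $d\ge3$, $\vartheta_j\in[\pi/6,\pi/3]$ and $c_j=1/(j\log(j+2))$ for $j\ge1$. Choose integers $n_1<n_2<\cdots$ successively large enough, and put $b_j=c_j2^{n_j}$. Then there are $\gamma>0$, $\omega=(\alpha,-1)$ with $\alpha\in[1,2]^{d-1}$, and $\nu_j=(P_j,Q_j,0,\dots,0,L_j)\in\mathbb Z_{\ge0}^d$ such that:*

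1. *$2^{n_j-1}<|\nu_j|\le2^{n_j}$, $|\nu_j|\le3|(P_j,Q_j)|$, and the polar angle of $(P_j,Q_j)$ is within $100^{-j}$ of $\vartheta_j$;*
2. *$\frac12e^{-b_j}\le\omega\cdot\nu_j\le e^{-b_j}$;*
3. *$|\omega\cdot\mu|\ge\gamma\exp(-|\mu|^{1/3})$ for all integer vectors $\mu\notin\bigcup_j\mathbb Z\nu_j$.*

*Proof.* Call $\omega$ Diophantine if $\inf_{\mu\ne0}|\mu|^d|\omega\cdot\mu|>0$. This holds for almost every $\alpha$. We construct Diophantine vectors $\omega^{(j)}=(\alpha^{(j)},-1)$, with $\alpha^{(j)}\in(1,2)^{d-1}$, which satisfy properties 2 and 3 strictly for the list $\nu_1,\dots,\nu_j$. Start from any Diophantine $\omega^{(0)}$ and a small $\gamma<1/2$.

Given $\omega^{(j-1)}$, let $N=2^{n_j}$ be large, and write $\mu'$ for the first $d-1$ coordinates of $\mu$. By the prime number theorem we can choose distinct primes $P_j,Q_j$ so that property 1 holds with $L_j=\lfloor\alpha^{(j-1)}\cdot\nu'_j\rfloor$.

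Let $Z$ be the cylinder of all $\alpha$ that satisfy property 2 strictly for $\nu_j$, and for which the component of $\alpha-\alpha^{(j-1)}$ orthogonal to $\nu'_j$ has length at most $1/N$. It has positive volume and lies within $O(1/N)$ of $\alpha^{(j-1)}$.

For $0<|\mu|\le N^{1/(2d+2)}$ and $\alpha\in Z$, the ratio $(\omega\cdot\mu)/(\omega^{(j-1)}\cdot\mu)$ tends to $1$ uniformly as $N\to\infty$. Also $|\omega^{(j-1)}\cdot\mu|\exp(|\mu|^{1/3})\to\infty$ as $|\mu|\to\infty$. So for large $N$ the earlier strict inequalities persist for all these $\mu$.

Now let $|\mu|>N^{1/(2d+2)}$ and $\mu\notin\mathbb Z\nu_j$. There are two cases.

- If $\mu'$ is not parallel to $\nu'_j$, its component orthogonal to $\nu'_j$ has length at least $1/N$. So property 3 fails on a fraction $O(N^2\exp(-|\mu|^{1/3}))$ of $Z$.
- Otherwise $\mu'=l\nu'_j$ with $l\in\mathbb Z$, and $\omega\cdot\mu$ is $l\,\omega\cdot\nu_j$ plus a nonzero integer. If $|l|\le e^{b_j}/2$, its modulus is at least $1/2$. If $|l|>e^{b_j}/2$, it varies by at least $1/4$ along the axis of $Z$, so property 3 fails on a fraction $O(\exp(-|\mu|^{1/3}))$.

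These fractions sum to $o(1)$ as $N\to\infty$. So $Z$ contains a suitable $\alpha^{(j)}$. The limit of the $\alpha^{(j)}$ has the required properties. ∎

*End of the proofs of Theorems 2 and 3.* Run Lemma 9 twice, with the same $n_j$.

- For $\tilde\omega$, take all $\vartheta_j=\pi/4$.
- For $\omega$, group the indices into blocks $q^2\le j<(q+1)^2$, $q\ge1$. In each block take the $\vartheta_j$ equally spaced in $[\pi/6,\pi/3]$.

Both vectors have rationally independent components. Both satisfy
$$\log(1/\Delta_n)=\max\{b_j:n_j\le n\}+O(2^{n/3}).$$
Neither is Bryuno, because $2^{-n_j}\log(1/\Delta_{n_j})\ge c_j$ and $\sum c_j=\infty$. Lemma 8 with $k_j=\lfloor\log_2b_j\rfloor$ gives $\beta(\tilde\omega)=\infty$.

It remains to show $\beta(\omega)=0$. Fix $r>0$. Write $\hat x=(x_1,x_2)$ and $\mathbf e_j=\hat\nu_j/|\hat\nu_j|$. Within block $q$, the $\mathbf e_j$ make angles of at least $1/(5q)$ with one another. Put $\sigma_q=\cos\frac1{5q}$ and $\rho_q=r\prod_{i<q}\sigma_i\ge r/2$. For $j$ in block $q$ define
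$$\pi_j(x)=\rho_q\max\Big(\sigma_q|\hat x|,\ \max_{j\le i<(q+1)^2}|\mathbf e_i\cdot\hat x|\Big).$$
These seminorms decrease with $j$ and are bounded by $r|x|$. For an absolute constant $c>0$ and all large $j$,
$$\pi_j(\nu_j)-\pi_{j+1}(\nu_j)\ge\rho_q(1-\sigma_q)|\hat\nu_j|\ge\frac{c\,r\,2^{n_j}}j\ge2(b_j+1).\tag{15}$$

Let $k$ be large and let $\mu\in R_k$ with $|\mu|<4^k$. By property 3, $\mu$ is a multiple of some $\nu_j$. By properties 1 and 2, $k$ lies in
$$I_j=\{k:\ 2^{(n_j-1)/2}<2^k\le b_j+1\}.$$
Since the $n_j$ grow fast, these intervals are nonempty, disjoint and in increasing order. Also $\sum_{k\in I_j}2^k\le2(b_j+1)$.

Let $p_k$ pass from $\pi_j$ to $\pi_{j+1}$ along $I_j$ by convex combinations, with steps proportional to $2^k$, and keep it constant between the intervals. By (15), inequality (1) holds for large $k$ and $|\nu|<4^k$. Lemma 4(c) gives $\beta(\omega)\le r$. Hence $\beta(\omega)=0$, which proves Theorem 2.

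Finally, take this $\omega=(\alpha,-1)$ in Theorem 3. The multi-index $Q=\nu'_j+(1,0,\dots,0)$ is nonnegative, and it satisfies $|Q|_1\le2^{n_j+1}$ and $|\lambda^Q-\lambda_1|\le2\pi e^{-b_j}$. Since $\sum c_j=\infty$, Bryuno's series for germs,
$$\sum_{k\ge1}2^{-k}\max_{2\le|Q|_1\le2^k,\ i}\log\frac1{|\lambda^Q-\lambda_i|},$$
diverges. This completes Theorem 3. ∎

## References

[AC] F. Argentieri, L. Corsi, *On the linearization of analytic diffeomorphisms of the torus*, arXiv:2404.04410.

[Be] U. Bessi, *An analytic counterexample to the KAM theorem*, Ergodic Theory Dynam. Systems 20 (2000).

[Bo] A. Bounemoura, *Some remarks on the optimality of the Bruno–Rüssmann condition*, Bull. Soc. Math. France 147 (2019), 341–353.

[Br] A. D. Bryuno, *Analytic form of differential equations I, II*, Trudy Moskov. Mat. Obšč. 25 (1971) and 26 (1972).

[CL] N. Chevallier, J. Lopes Dias, J. P. Gaivão, A. Marnat, N. Moshchevitin, *Brjuno condition through best approximations and the linearization problem*, arXiv:2607.25610.

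[D] A. M. Davie, *The critical function for the semistandard map*, Nonlinearity 7 (1994), 219–229.

[G] G. Gentile, *Degenerate lower-dimensional tori under the Bryuno condition*, arXiv:math/0507586.

[K] A. N. Kolmogorov, *On conservation of conditionally periodic motions for a small change in Hamilton's function*, Dokl. Akad. Nauk SSSR 98 (1954), 527–530.

[KWYZ] R. Krikorian, J. Wang, J. You, Q. Zhou, *Linearization of quasiperiodically forced circle flows beyond Brjuno condition*, Comm. Math. Phys. 358 (2018).

[M] J. Moser, *Convergent series expansions for quasi-periodic motions*, Math. Ann. 169 (1967).

[R] H. Rüssmann, *Invariant tori in non-degenerate nearly integrable Hamiltonian systems*, Regul. Chaotic Dyn. 6 (2001), 119–204.

[SZ] D. Salamon, E. Zehnder, *KAM theory in configuration space*, Comment. Math. Helv. 64 (1989).

[Y] J.-C. Yoccoz, *Théorème de Siegel, nombres de Bruno et polynômes quadratiques*, Astérisque 231 (1995), 3–88.
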